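\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\def\CC{{\mathbf C}}
\def\FF{{\mathbf F}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\ZZ{{\mathbf Z}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\gm{{\mathfrak m}}
\def\ac{\operatorname{ac}}
\def\ord{\operatorname{ord}}
\def\vol{\operatorname{vol}}
\def\Re{\operatorname{Re}}

\begin{document}

\title[The monodromy conjecture for composed functions]{The strong monodromy conjecture is stable under non-degenerate composition}
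\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $k$ be a number field and let $f_1,\dots,f_n$ be non-zero polynomials over $k$, in disjoint sets of variables, each vanishing at the origin. Let $P\in k[y_1,\dots,y_n]$ be non-zero, vanish at the origin, and be non-degenerate with respect to its Newton polyhedron $\Gamma$. Put $g=P(f_1,\dots,f_n)$. Guibert, Loeser and Merle \cite{GLM} computed the motivic nearby cycles of $g$, which come from the limit at infinity of its zeta function. This paper is about the poles of the zeta function, which are lost in that limit.

The strong monodromy conjecture of Igusa, Denef and Loeser \cite{De,DL92} predicts the following, for almost all primes. If $s_0$ is a pole of order $m$ of the local $p$-adic zeta function of a polynomial $f$, then $\Re s_0$ is a root of multiplicity at least $m$ of the Bernstein--Sato polynomial $b_f$. We say that $f$ has \emph{property} (M) if this remains true once the trivial pole and the trivial root $-1$ are removed, see \ref{zeta}. Our main result, Theorem \ref{MT}, is the implication
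\[
f_1,\dots,f_n\text{ have property (M)}\quad\Longrightarrow\quad P(f_1,\dots,f_n)\text{ has property (M)}.
\]
Nothing else is assumed about the $f_j$. The polynomial $P$ need not be convenient, simplicial or general.

For $P=y_1+y_2$ this is a Thom--Sebastiani theorem for the conjecture. For $f_j=y_j$ it gives the conjecture, \emph{with multiplicities}, for every non-degenerate polynomial. In particular $b_P(s)Z_{\mathrm{top},P}(s)$ is a polynomial (Corollary \ref{top}). The theorem can be iterated, so the conjecture holds unconditionally for every function built from coordinates and reduced plane curves by repeated non-degenerate compositions (Example \ref{curves}).

Loeser proved the conjecture for curves \cite{Lo88}, and for non-degenerate polynomials under non-resonance conditions \cite{Lo90}. The weaker form, with monodromy eigenvalues in place of roots, was treated for non-degenerate polynomials in three variables in \cite{LV,BV}, in four variables in \cite{ELT}, and for simplicial Newton polyhedra by Larson, Payne and Stapledon \cite{LPS}. Zeta functions of suspensions are computed in \cite{AGGL}. Recent cases of the strong form include poles of order at least $d-1$ in $d$ variables \cite{Es} and hyperplane arrangements \cite{Wu}.

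The proof goes through a condition that depends only on $\Gamma$ and on the poles attached to the $f_j$. Every pole attached to $g$ satisfies this condition (Theorem \ref{poles}), and the condition produces a root (Theorem \ref{roots}). The second step applies Kouchnirenko's Koszul argument \cite{Ko} to a Newton filtration shifted by a suitable monomial, and detects multiplicities through multiplication by $P$, as Varchenko detects Jordan blocks in \cite{Va}. From \cite{DL91} we borrow the use of intersection cohomology for exponential sums, from \cite{BM} the view of semigroup rings as sheaves on a fan, and from \cite{LPS} the use of face rings of links in this problem.

\section{Preliminaries}

\subsection{Zeta functions}\label{zeta}
Throughout, $K$ is a finite extension of a non-archimedean completion of $k$. Its residue characteristic lies outside a finite set that depends only on the polynomials at hand. We write $\cO$, $\gm$, $\varpi$ and $\FF_q$ for its valuation ring, maximal ideal, uniformizer and residue field, and $\ac y=y\varpi^{-\ord y}$. For a non-zero $f\in k[x_1,\dots,x_d]$ with $f(0)=0$ and a character $\chi$ of $\cO^\times$, set
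\[
Z_f(s,\chi)=\int_{\gm^d}\chi(\ac f)\,|f|^s\,dx .
\]
By \cite[\S3]{De}, this vanishes unless $\chi$ is trivial on $1+\gm$. It is a rational function of degree $\le0$ in $T=q^{-s}$, and its poles have negative rational real parts. Put $\widetilde Z_f(s,1)=(1-q^{-1-s})Z_f(s,1)$, and $\widetilde Z_f(s,\chi)=Z_f(s,\chi)$ for $\chi\ne1$.

Let $b_f$ be the Bernstein--Sato polynomial of $f$ at the origin and let $\widetilde b_f=b_f/(s+1)$. We say that $f$ has \emph{property} (M) if, for all $K$ and $\chi$, the real part of each pole of order $m$ of $\widetilde Z_f(s,\chi)$ is a root of multiplicity $\ge m$ of $\widetilde b_f$. The same is then true of $Z_f$ and $b_f$.

\subsection{}\label{osc}
Let $\psi$ be a character of $K$ that is trivial on $\gm$ but not on $\cO$. For $t\ge0$ and $u\in\cO^\times$ set $E_f(t,u)=\int_{\gm^d}\psi(u\varpi^{-t}f)\,dx$. Average $\chi(u)E_f(t,u)$ over $u$, multiply by $T^t$ and sum over $t$. For $\chi\neq1$ trivial on $1+\gm$, the result is a non-zero multiple of $Z_f(s,\chi^{-1})$. For $\chi=1$ it is
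\[
\frac1{1-T}\Bigl(Z_f(0,1)-\frac q{q-1}\widetilde Z_f(s,1)\Bigr).
\]
So $f$ has property (M) as soon as the following holds: for large $t$ in each residue class modulo some integer, $E_f(t,u)$ is a linear combination of sequences $t^{m-1}\lambda^t$ with $|\lambda|=q^{-\alpha}$ and $(s+\alpha)^m\mid\widetilde b_f$.

\subsection{Bernstein--Sato polynomials}\label{bs}
Let $\cO_X$ and $\cD_X$ be the germs at the origin of regular functions and differential operators on $\CC^d$. Let $B_f=\cO_X[\partial]\,\xi$, where $\xi=\delta(y-f)$ and $\partial=\partial/\partial y$, and put $s=-\partial y$. For $z=y$ or $z=\partial^{-1}$, let $\cB=B_f[z^{\pm1}]$ and $L=\cD_X[s,z]\,\xi$. Then $\cB=\bigcup_iz^{-i}L$ and $sz=z(s-1)$. The minimal polynomial of $s$ on $L/zL$ is $b_f$ if $z=y$. It is $\widetilde b_f$ if $z=\partial^{-1}$, by \cite[Theorem 0.3]{Sa}. After Fourier transformation, the latter fact gives an equation
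\begin{equation}\label{fe}
\widetilde b_f(\zeta\partial_\zeta)\,e^{\zeta f}=\zeta^{-1}Q\,e^{\zeta f},\qquad Q\in\cD_X[\zeta\partial_\zeta,\zeta^{-1}].
\end{equation}

\begin{lem}\label{model}
Let $-\beta$ be a root of multiplicity $\ge r\ge1$ of the minimal polynomial of $s$ on $L/zL$. There is a morphism of $\cD_X[y,\partial]$-modules from $B_f$ to a module of formal series $\sum_{e\in\beta+\ZZ}n_e$, with $n_e\in\cN_e$ and $n_e=0$ for $e\ll0$, such that:
\begin{enumerate}
\item $\cD_X$, $y$ and $\partial$ have degrees $0$, $1$ and $-1$, and $z$ is bijective;
\item $\varepsilon=\partial y-e$ is nilpotent on $\cN_e$;
\item $\xi$ is sent to a series $\sum_{e\ge\beta}\xi_e$ with $\varepsilon^{r-1}\xi_\beta\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $\cB/z^lL$ is a direct sum of generalized eigenspaces of $s$. The one with eigenvalue $-e$ is independent of $l\gg0$. Call it $\cB_e$, and let $L_e\subset\cB_e$ be the image of $L$. Then $z\cB_e=\cB_{e+1}$ and $zL_e\subset L_{e+1}$. Put $\cN_e=\cB_e/z^{e-\beta+1}L_{\beta-1}$. The components $\xi_e$ with $e<\beta$ vanish. The component $\xi_\beta$ generates $L_\beta/zL_{\beta-1}$ over $\cD_X[s]$, and this is the generalized $(-\beta)$-eigenspace of $L/zL$.
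\end{proof}

\subsection{Sheaves on fans}\label{pure}
Let $\theta_1,\dots,\theta_n$ be the coordinate functions on $\RR^n$, and consider a rational fan. A sheaf $\cF$ of graded modules over the conewise polynomial functions is \emph{pure} if, for each cone $C$, the module $\cF(C)$ is finite and free over the polynomial functions on $C$ and surjects onto $\cF(\partial C)$. Let $h_C(x)$ be the Hilbert series of $\cF(C)/(\theta)$. Let $\Pi_C(\cF)$ be the image in $\cF(C)/(\theta)$ of the sections vanishing on $\partial C$.

By the decomposition theorem \cite[\S2]{BBFK}, $\cF$ is a direct sum of simple sheaves indexed by the cones, with multiplicity spaces $\Pi_C(\cF)$. The stalks of the simple sheaves are given by $g$-polynomials. By the inversion formula of \cite[\S8]{St92}, the Hilbert series of $\Pi_C(\cF)$ is therefore
\begin{equation}\label{mob}
(\Pi_xh)(C):=\sum_{C'\le C}(-1)^{\dim C-\dim C'}g^*_{C',C}(x)\,h_{C'}(x),
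\end{equation}
where $g^*_{C',C}$ is the $g$-polynomial of the order dual of the interval $[C',C]$. In particular, \emph{$\cF$ is determined up to isomorphism by the series $h_C$}. We allow rational degrees, treating each class modulo $\ZZ$ separately.

\subsection{}\label{tri}
Let $C$ be a triangulated cone whose rays have chosen generators $v_i\in\ZZ^n$. We identify a simplex with its set of indices, and call it \emph{interior} if it is not contained in $\partial C$. Let $x_i$ be the function, linear on each simplex, that is $1$ at $v_i$ and $0$ at the other generators. The $x_i$ generate the face ring. We write $x_\sigma=\prod_{i\in\sigma}x_i$. For $F$ in the ideal spanned by the monomials with interior support, set
\[
\int_CF=\sum_{\sigma\text{ maximal}}\frac{F|_\sigma}{\vol\sigma\cdot x_\sigma|_\sigma},
\]
where $\vol\sigma$ is the index in $\ZZ^n\cap\RR C$ of the lattice generated by $\sigma$. This is a polynomial function on $\RR C$, of degree $\deg F-\dim C$ when $F$ is homogeneous \cite{Br97}.

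For a simplex $\sigma$ and a face $C'$ of $C$, let $\cF^\sigma(C')$ be the face ring of the star of $\sigma$ in $C'$, taken to be zero if $\sigma\not\subset C'$. Stars are Cohen--Macaulay, so $\cF^\sigma$ is a pure sheaf.

\begin{lem}\label{dual}
Suppose $\Pi_C(\cF^\sigma)\ne0$. Then there are monomials $x^l$ and $x^{l'}$ in the vertices of the link of $\sigma$ such that $\sigma\cup\operatorname{supp}l$ and $\sigma\cup\operatorname{supp}l'$ are interior and $\int_Cx_\sigma x^{l+l'}$ is a non-zero constant.
\end{lem}

\begin{proof}
The sections vanishing on $\partial C$ form the ideal $\mathfrak a$ generated by the link monomials $x^l$ with $\sigma\cup\operatorname{supp}l$ interior. By hypothesis one of these is non-zero in $\cF^\sigma(C)/(\theta)$. The link is a ball or a sphere, and $\mathfrak a$ is the canonical module \cite[II.7]{St96}. So $(a,b)\mapsto\int_Cx_\sigma ab$ is a perfect pairing between $\cF^\sigma(C)/(\theta)$ and $\mathfrak a/(\theta)\mathfrak a$. It remains to choose a monomial $x^{l'}\in\mathfrak a$ that pairs non-trivially with $x^l$. It may be taken in the link, since modulo $(\theta)$ the $x_i$, $i\in\sigma$, are combinations of link variables.
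\end{proof}

\section{Poles and roots of a composed function}

\subsection{The fan of $P$}\label{fan}
We count the empty set among the compact faces $\delta$ of $\Gamma$. Let $P_\delta$ be the part of $P$ supported on $\delta$, let $C_\delta$ be the cone over $\delta$, and let $d_\delta=\dim C_\delta$. Non-degeneracy means that $P_\delta$ has no critical point on $(\CC^\times)^n$ for $\delta\ne\emptyset$.

Choose integers $M_j\ge2$ such that $\sum\theta_j/M_j$ does not vanish identically on any non-zero intersection of a space $\RR C_\delta$ with a coordinate subspace. For $\eta>0$, let $\Gamma_\eta$ be the Newton polyhedron generated by $\Gamma$ and the points $M_j\mathbf e_j/\eta$. For small $\eta$, the cones over its compact faces form a fan $\Sigma$ which is independent of $\eta$, has support $\RR_+^n$ and contains every $C_\delta$.

Each cone of $\Sigma$ has the form $C=C_\delta+\RR_+^J$. The sum is direct. Indeed, the form defining the face is $1$ on $\delta$ and equals $\eta\sum\theta_j/M_j$ on $\RR^J$, and for small $\eta$ these two conditions would conflict on a non-zero $\RR C_\delta\cap\RR^J$. As generators $v_i$ of the rays of $\Sigma$ we take the vertices of $\Gamma$ and certain $M_j\mathbf e_j$. The latter are called \emph{auxiliary}.

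Let $\kappa$ be the conewise linear function equal to $1$ at the vertices of $\Gamma$ and to $0$ at the auxiliary vertices. Define $\kappa'$ with $0$ and $1$ exchanged, and put $\deg=\kappa+\kappa'$. For a maximal cone $F$, let $\kappa_F$ be the linear form that agrees with $\kappa$ on $F$. The Newton function $\nu=\kappa+\eta\kappa'$ of $\Gamma_\eta$ is concave. Letting $\eta\to0$ gives $\kappa\le\kappa_F$ on $\RR^n_+$.

\subsection{Effective pairs}\label{eff}
Let $\Lambda$ be a coset of $\ZZ^n$ in $\QQ^n$. For $C=C_\delta+\RR_+^J$ in $\Sigma$, let $\cR(C)$ be the span of the monomials $y^\gamma$, $\gamma\in C\cap\Lambda$, graded by $\deg$. Let $\theta_j$ act by multiplication by $y_j\,\partial W_C/\partial y_j$, where $W_C=P_\delta+\sum_{j\in J}y_j^{M_j}$. Then $\kappa$ acts by multiplication by $P_\delta$. Restriction to a face kills the monomials outside that face. Since the sum $C_\delta+\RR_+^J$ is direct, $W_C$ is non-degenerate. Normal semigroup rings are Cohen--Macaulay, so $\cR$ is pure, cf.\ \cite{Ko,BM}.

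If $B$ is a subfan whose support is the cone over an $(n-1)$-ball, then $\cR(B)$ is free over $\CC[\theta]$. The argument is that of \cite{Ko}. The cellular complex
\[
0\to\cR(B)\to\bigoplus_{\dim C=n}\cR(C)\to\bigoplus_{\dim C=n-1}\cR(C)\to\cdots,
\]
where $C$ runs over the cones of $B$ not contained in $\partial B$, is exact monomial by monomial, and $\cR(C)$ has depth $\dim C$.

A triangulation $\Sigma'$ of $\Sigma$ with the same rays gives a second sheaf $\cR'$ on $\Sigma$, with the same graded vector spaces. Now $y^\gamma y^{\gamma'}=0$ unless $\gamma$ and $\gamma'$ lie in a common simplex, and $x_i$ acts as $y^{v_i}$. Call $b=\sum_{i\in\sigma}b_iv_i$ a \emph{box point} of $\sigma$ if $0<b_i<1$ for all $i\in\sigma$. Then $\cR'$ is the direct sum of the sheaves $y^b\cF^\sigma$ over the box points $b\in\Lambda$. So it is pure, and by \ref{pure}
\begin{equation}\label{iso}
\cR\simeq\cR'.
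\end{equation}

Now fix $\beta\in\QQ_{>0}^n$, a set $S\subset\{j\mid\beta_j=1\}$ and $r\in\ZZ_{>0}^n$. Take $\Lambda=-\beta+\ZZ^n$ and write $(\theta^r)=(\theta_1^{r_1},\dots,\theta_n^{r_n})$. For $\alpha\in\QQ_{>0}$, let $B$ be the subfan generated by the maximal cones $F$ with $\kappa_F(\beta)\le\alpha$. These correspond to the facets of $\Gamma_\eta$ visible from $\beta/\alpha'$, for $\alpha'$ slightly larger than $\alpha$ and $\eta$ small. Hence $B$, if non-empty, is the cone over a ball.

A point $\mu\in\Lambda\cap|B|$ is \emph{admissible} if $\mu_j>0$ for all $j\in S$ and $\mu$ lies in no maximal cone $F$ with $\kappa_F(\beta)<\alpha$. We call $(\alpha,m)$ \emph{effective for $(\beta,S,r)$} if
\begin{equation}\label{effeq}
\kappa^{m-1}y^\mu\notin(\theta^r)\,\cR(B)\qquad\text{for some admissible }\mu .
\end{equation}
The admissible monomials span the sections on $B$ that vanish on a certain subfan. By \eqref{iso}, we may therefore test \eqref{effeq} in $\cR'$, for any triangulation. In particular the condition does not depend on the coefficients of $P$.

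\begin{theorem}\label{MT}
Let $P$ and $f_1,\dots,f_n$ be as in the introduction. If every $f_j$ has property {\rm(M)}, then so does $g=P(f_1,\dots,f_n)$.
\end{theorem}

\begin{proof}
Let $d^\times y$ be the Haar measure giving volume $1$ to $\cO^\times$. By \ref{zeta} and Fourier inversion, the image of $dx$ under $f_j$ is a finite linear combination of measures
\[
\chi_j(\ac y)\,(\ord y)^{e}\,|y|^{\beta_j}\,d^\times y
\]
on $\gm\setminus\{0\}$. Here $-\beta_j$ is a pole of $Z_{f_j}(s,\chi_j^{-1})$, of some order $r_j>e$. Hence $E_g(t,u)$ is a linear combination of Taylor coefficients, modulo $(\theta^r)$, of functions $I(t,\beta+\theta)$, where
\[
I(t,\beta)=\int_{(\gm\setminus\{0\})^n}\psi\bigl(u\varpi^{-t}P(y)\bigr)\prod_j\chi_j(\ac y_j)\,|y_j|^{\beta_j}\,d^\times y_j .
\]
Put
\begin{equation}\label{S}
S=\{j\mid\chi_j=1,\ q^{1-\beta_j}=1\}.
\end{equation}
By property (M), $-\Re\beta_j$ is a root of multiplicity $\ge r_j$ of $b_{f_j}$ if $j\in S$, and of $\widetilde b_{f_j}$ if $j\notin S$. The result now follows from \ref{osc} and Theorems \ref{poles} and \ref{roots}.
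\end{proof}

\begin{theorem}\label{poles}
Let $\chi_1,\dots,\chi_n$ be trivial on $1+\gm$, let $\beta\in\CC^n$ satisfy $\Re\beta\in\QQ_{>0}^n$, and define $S$ by \eqref{S}. For large $t$ in each residue class modulo a suitable integer, $I(t,\beta+\theta)$ is congruent modulo $(\theta^r)$ to a finite sum of terms $c(\theta)\,t^{m-1}\lambda^t$, where $|\lambda|=q^{-\alpha}$ and $(\alpha,m)$ is effective for $(\Re\beta,S,r)$.
\end{theorem}

\begin{proof}
Cut the integral according to $w=\ord y\in\ZZ_{>0}^n$. If $\min_{v\in\Gamma}w\cdot v<t$, the contribution vanishes by Hensel's lemma, because the face polynomials have no critical points on the torus modulo $\gm$. The remaining $w$ are the lattice points of
\[
Q_t=\{w\mid w\cdot v\ge t\text{ for }v\in\Gamma,\ \ M_jw_j\ge1\text{ for all }j\}.
\]
For large $t$ the normal fan of $Q_t$ is $\Sigma$. Put $\delta(w)=\{v\in\Gamma\mid w\cdot v=t\}$. Then
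\begin{equation}\label{I}
\begin{split}
I(t,\beta)&=\sum_{w\in Q_t\cap\ZZ^n}q^{-w\cdot\beta}\,\Phi(\delta(w)),\\
\Phi(\delta)&=\frac1{(q-1)^n}\sum_{y\in(\FF_q^\times)^n}\chi(y)\,\psi(uP_\delta(y)).
\end{split}
\end{equation}

Call a compact face $\delta$ \emph{thick} if, for some triangulation $\cT$ of $C_\delta$ with the same rays, there is a monomial $x^{\mathbf k}$ of degree $d_\delta$ with interior support such that
\begin{equation}\label{thick}
\int_{C_\delta}x^{\mathbf k}\ne0\qquad\text{and}\qquad\sum_ik_iv_{ij}\ne1\ \text{ for all }j\in S.
\end{equation}
The empty face is thick. For each thick $\delta$, fix such $\cT$ and $\mathbf k$.

Pull successively all the vertices of $\Sigma$ that are not in $\delta$. Every cone then becomes the join of a simplex with a face of $C_\delta$, so $\cT$ extends by joins to a triangulation $\Sigma'$ of $\Sigma$. Let $\mathrm{Lk}$ be the set of simplices $\tau$ with no vertex in $\delta$ such that $C_\delta*\tau$ is one of the pulled cones. The maximal simplices of $\Sigma'$ that contain an interior simplex of $\cT$ are joins $\sigma*\tau$, with $\sigma$ maximal in $\cT$ and $\tau$ maximal in $\mathrm{Lk}$. We have $\vol(\sigma*\tau)=\vol\sigma\cdot\vol\tau$, where $\vol\tau$ is taken modulo $\RR C_\delta$. For a compact face $\delta'$, put
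\[
\Psi_\delta(\delta')=\sum_{\tau\in\mathrm{Lk},\ \tau\subset C_{\delta'}}\Bigl(\frac q{1-q}\Bigr)^{|\tau|}\quad\text{if }\delta'\supset\delta,
\]
and $\Psi_\delta(\delta')=0$ otherwise.

\begin{lem}\label{span}
The function $\Phi$ is a linear combination of the functions $\Psi_\delta$ with $\delta$ thick.
\end{lem}

\begin{proof}
For a function $h$ on compact faces, let $h^\sharp$ be the transform \eqref{mob}, at $x=q$, of the function $\delta\mapsto(1-q)^{d_\delta}h(\delta)$. The map $h\mapsto h^\sharp$ is bijective, and the $\Psi_\delta$ are linearly independent. So it is enough to show that $\Phi^\sharp$ and all the $\Psi_\delta^\sharp$ are supported on thick faces.

Let $\sigma$ be a maximal simplex of $\cT$. The Hilbert series of $\cF^\sigma(C_{\delta'})$ at $x=q$ is $(1-q)^{-d_\delta}\Psi_\delta(\delta')$. Hence $\Psi_\delta^\sharp(\delta')\ne0$ implies $\Pi_{C_{\delta'}}(\cF^\sigma)\ne0$. Take $l$ and $l'$ as in Lemma \ref{dual}. By the join structure, the integral of $x^{\mathbf k}x^{l+l'}$ over $C_{\delta'}$ is a non-zero multiple of that of $x_\sigma x^{l+l'}$. Let $j\in S$ be such that $\theta_j$ is not zero on $\delta'$. If $\theta_j$ is not zero on $\delta$, then $\sum k_iv_{ij}\ge2$. Otherwise $\sum l_iv_{ij}$ and $\sum l'_iv_{ij}$ are both positive. So $\delta'$ is thick.

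Now consider $\Phi$. The character $\chi$ corresponds to a coset $\Lambda=\rho+\ZZ^n$, with $(q-1)\rho\in\ZZ^n$ and $\rho_j=0$ for $j\in S$. Let $T_\delta$ be the torus with character lattice $\ZZ^n\cap\RR C_\delta$. If $\Lambda$ does not meet $\RR C_\delta$, then $\Phi(\delta)=0$, and we put $V(\delta)=0$. Otherwise $\chi$ factors through $T_\delta$. By \cite{AS,Fu}, the compactly supported cohomology of $\mathcal L_\chi\otimes\mathcal L_\psi(uP_\delta)$ on $T_\delta$ is then concentrated in degree $d_\delta$. Its dimension $V(\delta)$ is the normalized volume of the convex hull of $0$ and $\delta$, and the trace of Frobenius on it is $(1-q)^{d_\delta}\Phi(\delta)$.

Suppose $\Phi^\sharp(\delta)\neq0$, so that $\chi$ factors through $T_\delta$. Let $\mathcal I$ be the intermediate extension of $\mathcal L_\chi[d_\delta]$ to the affine toric variety $\operatorname{Spec}\FF_q[C_\delta\cap\ZZ^n]$. Its restriction to an orbit $T_{\delta'}$ is described in \cite{DL91,Fu}. It vanishes unless $\chi$ factors through $T_{\delta'}$. In that case, its cohomology sheaf in degree $2i-d_\delta$ is a sum of copies of $\mathcal L_\chi(-i)$, counted by the coefficient of $x^i$ in $g^*_{C_{\delta'},C_\delta}$, and $2i<d_\delta-d_{\delta'}$ if $\delta'\neq\delta$.

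It follows that $H^*_c(\mathcal I\otimes\mathcal L_\psi(uP_\delta))$ vanishes in positive degrees. It vanishes in negative degrees by Artin's theorem. Summing over the orbits, $\Phi^\sharp(\delta)$ is the trace of Frobenius on a space of dimension $(\Pi_1V)(C_\delta)$. Choose any triangulation with the same rays, and form $\cR'$ with the coset $\Lambda$. The rank of $\cR'(C_{\delta'})$ is $V(\delta')$, so this dimension is that of $\Pi_{C_\delta}(\cR')$.

Therefore $\Pi_{C_\delta}(\cF^\sigma)\ne0$ for some simplex $\sigma$ that has a box point $b\in\Lambda$. Take $l$ and $l'$ as in Lemma \ref{dual}. The exponent of $x_\sigma x^{l+l'}$ is the sum of
\[
b+\sum l_iv_i\qquad\text{and}\qquad\sum_{i\in\sigma}v_i-b+\sum l'_iv_i .
\]
Both points are interior to $C_\delta$, and their $j$-th coordinates are integers for $j\in S$. So the $j$-th coordinate of their sum is $0$ or at least $2$, and $\delta$ is thick.
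\end{proof}

We may thus replace $\Phi$ in \eqref{I} by $\Psi_\delta$, for a fixed thick face $\delta$. Denote the resulting sum by $I_\delta$.

\begin{lem}\label{expand}
For large $t$ in each residue class modulo a suitable integer, $I_\delta(t,\beta+\theta)$ is a finite sum of terms
\begin{equation}\label{term}
\lambda^t\int_{\RR^n_+}x_\Delta\,x_Z\,x_E\;U\;q^{-t\kappa},
\end{equation}
computed on $\Sigma'$. Here $U$ is a power series in the $x_i$ that does not depend on $t$, the sets $\Delta$ and $E$ are disjoint, $\Delta\cup E$ is a simplex, and $Z\subset\Delta$. Moreover:
\begin{enumerate}
\item $\Re\beta=\sum_{i\in\Delta}b_iv_i$, with $b_i\in\ZZ_{>0}$ for $i\in Z$, and $|\lambda|=q^{-\alpha}$ with $\alpha=\sum b_i\kappa(v_i)$;
\item if $j\in S$, if $i$ is the only element of $\Delta\cup E$ with $v_{ij}>0$, and if $v_{ij}=1$, then $i\in Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a_i$ be the indicator function of $\ZZ_{\geq1}$ if $v_i$ is auxiliary, and let $a_i=\mathbf 1_{\ZZ_{\ge t}}+\frac q{1-q}\mathbf 1_{\{t\}}$ otherwise. Apply Brion's formula \cite{Br88} to each face of $Q_t$ on which $w\cdot v=t$ for all vertices $v$ of some $\delta*\tau$. The formula holds for any simplicial refinement of the normal fan. It gives an identity of meromorphic functions,
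\[
I_\delta(t,\beta)=\sum_{\tau\text{ maximal in }\mathrm{Lk}}\ \ \sum_{w\in\ZZ^n,\ w|_\delta=t}q^{-w\cdot\beta}\prod_{i\in\tau}a_i(w\cdot v_i).
\]
On a suitable residue class of $t$, either $w|_\delta=t$ has no integral solution, or it has one of the form $w(t)=w^0+tw^1$ with $w^0|_\delta=0$ and $w^1|_\delta=1$. Put $\Omega=(2\pi\sqrt{-1}/\log q)\,\ZZ$. By orthogonality of characters, the inner sum equals
\[
\frac1{\vol\tau}\sum_c q^{-w(t)\cdot(\beta-\sum c_iv_i)}\prod_{i\in\tau}q^{-t\kappa(v_i)c_i}\,\varphi_i(c_i).
\]
Here $c\in(\CC/\Omega)^\tau$ runs over the solutions of $\beta-\sum c_iv_i\in\CC C_\delta+\Omega^n$, and
\[
\varphi_i(c)=\frac{q^{-c}}{1-q^{-c}}\ \text{ for $v_i$ auxiliary},\qquad
\varphi_i(c)=\frac{q^{1-c}-1}{(q-1)(1-q^{-c})}\ \text{ otherwise}.
\]
Each $\varphi_i$ has a single pole in $\CC/\Omega$, at $0$. It is simple, with residue $1/\log q$. If $v_i$ is not auxiliary, $\varphi_i$ vanishes at $1$.

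Replacing $\beta$ by $\beta+\theta$ replaces $c_i$ by $c_i+x_i$, where the $x_i=x_i(\theta)$ are the coordinates of $\theta$ on $\tau$ modulo $\CC C_\delta$. Group the pairs $(\tau,c)$ according to $\tau_0=\{i\mid c_i\ne0\}$ and $c|_{\tau_0}$. Each group contains every maximal $\tau\supset\tau_0$ exactly once. Its contribution is
\begin{equation}\label{group}
\lambda^t\sum_{\tau\supset\tau_0}\frac{x_{\tau_0}\,x_{Z_0}\,U_0\;q^{-t\kappa}}{\vol\tau\cdot x_\tau},
\end{equation}
where $Z_0$ is the set of non-auxiliary $i\in\tau_0$ with $c_i=1$, and $U_0$ is a power series common to all $\tau$. Also $|\lambda|=q^{-\kappa_F(\Re\beta)}$ for any maximal cone $F\supset C_\delta*\tau_0$.

Next we spread \eqref{group} over $\cT$. Write $(x)_l=x(x-1)\cdots(x-l+1)$. The polynomial $\prod_i(x_i)_{k_i}$ is $x^{\mathbf k}$ plus monomials of lower degree with the same support. So its integral over $C_\delta$ is the non-zero constant in \eqref{thick}. Evaluate the sum defining this integral at the point
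\[
\Bigl(\Re\beta-\sum_{i\in\tau_0}\Re(c_i)\,v_i\Bigr)+\Bigl(\theta-\sum_{i\in\tau}x_iv_i\Bigr)\in\CC C_\delta .
\]
On a maximal $\sigma\in\cT$, the coordinates of this point are $b_i+x_i$. Here the $b_i$ are the coordinates of the first bracket, and the $x_i$ are taken on $\sigma*\tau$. Multiply the $\tau$-term of \eqref{group} by this sum and divide by the constant. Group the simplices $\sigma$ according to $\sigma_0=\{i\in\sigma\mid b_i\ne0\}$ and $b|_{\sigma_0}$. Again each group contains every maximal $\sigma\supset\sigma_0$. In such a group,
\[
\frac{\prod_i(b_i+x_i)_{k_i}}{\prod_{i\in\sigma}(b_i+x_i)}=\frac{x_{\sigma_0}\,x_{Z_1}\,x_E\,U_1}{x_\sigma},
\]
where $Z_1=\{i\in\sigma_0\mid b_i\in\{1,\dots,k_i-1\}\}$, $E=\operatorname{supp}\mathbf k\setminus\sigma_0$, and $U_1$ is a power series. The support of $\mathbf k$ is interior in $\cT$, so we obtain \eqref{term} with $\Delta=\sigma_0\cup\tau_0$ and $Z=Z_0\cup Z_1$. Assertion (1) holds with $b_i=\Re c_i$ for $i\in\tau_0$.

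In the situation of (2), we have $i\in\Delta$ and $b_i=1$, because $\Re\beta_j=1$. The vertex $v_i$ is not auxiliary, because $M_j\ge2$. If $\theta_j$ vanishes on $\delta$, then $i\in\tau_0$ and $c_i\equiv\beta_j\equiv1$ modulo $\Omega$, so $i\in Z_0$. Otherwise $\sum_lk_lv_{lj}\ge2$ by \eqref{thick}. As $\operatorname{supp}\mathbf k\subset\Delta\cup E$, this forces $k_i\ge2$, so $i\in Z_1$.
\end{proof}

It remains to show that $(\alpha,m)$ is effective whenever the coefficient of $t^{m-1}\lambda^t$ in \eqref{term} is not in $(\theta^r)$. This means that
\begin{equation}\label{nonzero}
\int x_\Delta x_Zx_E\,\kappa^{m-1}\,U\notin(\theta^r).
\end{equation}
Put $b_i=0$ for $i\in E$. For $i\in\Delta\cup E$, define $t_i=0$ if $i\notin Z$ and $b_i\in\ZZ_{>0}$. Otherwise let $t_i$ be the element of $(0,1]$ congruent to $-b_i$ modulo $\ZZ$. Set
\[
\mu=\sum t_iv_i\in-\Re\beta+\ZZ^n,\qquad\mu'=\sum_\Delta v_i+\sum_Zv_i+\sum_Ev_i-\mu .
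\]
Both are non-negative combinations of the vertices of $\Delta\cup E$. Every $v_i$ with $b_i<0$ occurs in $\mu$, and every $v_i$ with $b_i>0$ occurs in $\mu'$. For a maximal cone $F$ of $\Sigma$,
\[
\kappa_F(\Re\beta)-\alpha=\sum_{i\in\Delta}b_i\bigl(\kappa_F(v_i)-\kappa(v_i)\bigr).
\]
Each difference on the right is $\ge0$, and it is $0$ if $v_i\in F$. So the left side is $\ge0$ if $\mu\in F$, and $\le0$ if $\mu'\in F$. It is $0$ if $F$ contains $\Delta\cup E$, and so $\mu\in|B|$.

Suppose $\mu_j=0$ for some $j\in S$. Then every $i\in\Delta\cup E$ with $v_{ij}>0$ has $i\notin Z$ and $b_i\in\ZZ_{>0}$. Since $\sum b_iv_{ij}=1$, there is exactly one such $i$, and $v_{ij}=1$. This contradicts Lemma \ref{expand}(2). Thus $\mu$ is admissible.

Finally, suppose $\kappa^{m-1}y^\mu\in(\theta^r)\cR'(B)$. Every simplex containing $\mu'$ lies in $|B|$, and all coordinates of $\mu'$ are positive. So multiplication by $y^{\mu'}$, followed by projection onto the summand of the box point $0$, maps $\cR'(B)$ to the ideal of the face ring spanned by the monomials with interior support. This map is linear over the face ring and sends $y^\mu$ to $x_\Delta x_Zx_E$. Integrating against $U$ contradicts \eqref{nonzero}. Hence $(\alpha,m)$ is effective.
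\end{proof}

\begin{theorem}\label{roots}
Allow $P$ and the $f_j$ to have complex coefficients, and let $(\alpha,m)$ be effective for $(\beta,S,r)$. Assume that $-\beta_j$ is a root of multiplicity $\ge r_j$ of $b_{f_j}$ for $j\in S$, and of $\widetilde b_{f_j}$ for $j\notin S$. Then $(s+\alpha)^m$ divides $\widetilde b_g$.
\end{theorem}

\begin{proof}
Fix an admissible $\mu$ satisfying \eqref{effeq}. Let $e^0_j$ be the least element of $\beta_j+\ZZ$ with $e_j^0-\beta_j+\mu_j\ge0$. For $j\in S$, $\mu_j$ is a positive integer, so $e^0_j\le0$. We may therefore apply Lemma \ref{model} to $f_j$, with $z=y$ if $e_j^0\le0$ and with $z=\partial^{-1}$ if $e^0_j>0$. Since $\partial y$ is invertible on $\cN_e$ for $e\ne0$, in both cases
\begin{equation}\label{bij}
\begin{aligned}
y&:\cN_e\to\cN_{e+1}&&\text{is bijective for }e\ge e_j^0,\\
\partial&:\cN_{e+1}\to\cN_e&&\text{is bijective for }e<e^0_j .
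\end{aligned}
\end{equation}
Take the exterior product over $j$ and localize at the origin of the product $X$ of the source spaces. We get a module of series indexed by $e\in\beta+\ZZ^n$, with each $e_j$ bounded below, and an element $\xi=\sum_{e\ge\beta}\xi_e$. Let $N$ be the component of degree $\beta$. Then $\CC[\varepsilon_1,\dots,\varepsilon_n]\,\xi_\beta\simeq\CC[\varepsilon]/(\varepsilon^{r'})$ for some $r'\ge r$.

Let $\cN$ be the space of Laurent polynomials in two variables $\zeta,\omega$ with coefficients in this module of series. Put
\[
W=\zeta P+\omega\sum_jy_j^{M_j},\qquad\nabla_j=\partial_j+\frac{\partial W}{\partial y_j},\qquad\Theta=\zeta\partial_\zeta+\zeta P .
\]
The map $h\,e^{W(f)}\mapsto h\,\xi$, with values in $\cN/\sum\nabla_j\cN$, is $\cD_X$-linear and takes $\zeta\partial_\zeta$ to $\Theta$. Multiplying the equation \eqref{fe} for $g$ by $\exp(\omega\sum f_j^{M_j})$, we obtain
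\begin{equation}\label{rel}
\widetilde b_g(\Theta)\,\xi-\zeta^{-1}Q'\xi\in\sum\nabla_j\cN,\qquad Q'\in\cD_X[\Theta,\zeta^{-1},\omega].
\end{equation}

Let $\cM(e)\subset\cN$ consist of the series supported in degrees $\ge e$. Put $\cM=\cM(e^0)$ and $D_j=\nabla_jy_j$. Consider the Koszul complex of the $\nabla_j$ whose term of index $J\subset\{1,\dots,n\}$ is $\cM(e+\sum_{j\in J}\mathbf e_j)$. If $e\le e^0$ and we lower $e_j$ by one, the complex grows by a quotient on which $\nabla_j$ acts as $\partial_j$. This quotient is acyclic by \eqref{bij}. Hence $\cM/\sum D_j\cM=\cN/\sum\nabla_j\cN$, and the left side of \eqref{rel} lies in $\sum D_j\cM$.

Using \eqref{bij} again, identify the component of degree $e\ge e^0$ with $Ny^\gamma$, where $\gamma=e-\beta+\mu$ runs over $\Lambda\cap\RR_+^n$. This is the shift announced in the introduction: $\xi_\beta$ now sits at $y^\mu$. On $Ny^\gamma$,
\[
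D_j=(\gamma_j+\beta_j-\mu_j+\varepsilon_j)+y_j\,\partial W/\partial y_j .
\]
Choose a rational $\eta$ that is small in the sense of \ref{fan} and satisfies $\eta\deg_\omega Q'<1$. Give $Ny^\gamma\zeta^a\omega^l$ the weight $\nu(\gamma)-a-\eta l$. The weights form a discrete set, and they are bounded below on each element of $\cM$. The operators $D_j$, $\Theta$ and $\cD_X$ do not lower them. The element $\xi$ has leading term $\xi_\beta y^\mu$, of weight $\nu(\mu)$, while $\zeta^{-1}Q'\xi$ has weight $>\nu(\mu)$.

The associated graded space splits according to the values of $\kappa(\gamma)-a$ and $\kappa'(\gamma)-l$. Forgetting $\zeta$ and $\omega$ identifies each piece with the direct summand of $N\otimes\cR(\Sigma)$ on which $(\kappa(\gamma),\kappa'(\gamma))$ has a given class modulo $\ZZ^2$. There $D_j$ acts as
\[
(\gamma_j+\beta_j-\mu_j+\varepsilon_j)+\theta_j .
\]
Since $\cR(\Sigma)$ is free over $\CC[\theta]$, filtering by $\deg$ shows that these operators have no higher Koszul homology. So, by subtracting finitely many Koszul boundaries, we can write the left side of \eqref{rel} as $\sum D_jn_j$ with all $n_j$ of weight $\ge\nu(\mu)$. We now pass to the piece containing $y^\mu$ and restrict from $\Sigma$ to $B$. Denote the corresponding summand of $\cR(B)$ by $R$, and put
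\[
H(N)=(N\otimes R)\Big/\sum D_j(N\otimes R).
\]
We have shown that $\widetilde b_g(\Theta)$ kills the class of $\xi_\beta y^\mu$ in $H(N)$. On $Ny^\gamma$, the operator $\Theta$ acts as the scalar $\kappa(\gamma)-\kappa(\mu)$ plus the operator $\kappa$ of \ref{eff}.

The module $R$ is also free over $\CC[\theta]$, so $H$ is an exact functor of the $\CC[\varepsilon]$-module $N$. We may thus assume that $N=\CC[\varepsilon]/(\varepsilon^{r'})$ and $\xi_\beta=1$. Two facts about the class $[y^\mu]$ will finish the proof.

First, $\Theta+\alpha$ is nilpotent on $[y^\mu]$. Let $F$ be a maximal cone of $B$ containing $\mu$. Admissibility gives $\kappa_F(\beta)=\alpha$. Therefore the operator
\[
\Theta+\alpha+\kappa_F(\varepsilon)-\kappa_F(D_1,\dots,D_n)
\]
is zero after restriction to $F$. These operators commute, and they preserve the span of the monomials whose smallest cone contains $\mu$. So their product over all such $F$ kills $y^\mu$. In $H(N)$ this says that $\prod_F(\Theta+\alpha+\kappa_F(\varepsilon))[y^\mu]=0$, and the $\varepsilon_j$ are nilpotent.

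Second, $(\Theta+\alpha)^{m-1}[y^\mu]\ne0$. Filter $N\otimes R$ by $\deg$, giving each $\varepsilon_j$ degree $1$. The leading terms $\varepsilon_j+\theta_j$ of the $D_j$ form a regular sequence, so the graded space associated with $H(N)$ is $R/(\theta^{r'})R$. The leading term of $(\Theta+\alpha)^{m-1}y^\mu$ is $\kappa^{m-1}y^\mu$, which is non-zero in that quotient by \eqref{effeq}.

Hence every polynomial in $\Theta$ that kills $[y^\mu]$ is divisible by $(\Theta+\alpha)^m$.
\end{proof}

\begin{cor}\label{top}
Let $P$ be a non-zero complex polynomial that vanishes at the origin and is non-degenerate with respect to its Newton polyhedron. Let $Z_{\mathrm{top},P}$ be its topological zeta function at the origin. Then $b_P(s)Z_{\mathrm{top},P}(s)$ is a polynomial. The same holds for every polynomial with property {\rm(M)}. If $P$ is defined over a number field, then it has property {\rm(M)}.
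\end{cor}

\begin{proof}
A coordinate function has property (M), since its $\widetilde Z$ has no pole. So the last assertion is Theorem \ref{MT} with $f_j=y_j$.

To pass to $Z_{\mathrm{top}}$ we argue as in \cite[\S2]{DL92}. Over the unramified extension of degree $e$, Denef's formula expresses $q^{ed}Z_f(s,1)$ on a resolution as
\[
\sum_I\#E_I^\circ(\FF_{q^e})\prod_{i\in I}\frac{q^e-1}{q^{e(\nu_i+N_is)}-1},
\]
where the $E_I^\circ$ are the strata over the origin. Suppose that the coefficient of $(s-s_0)^{-m}$ at a rational point $s_0$ vanishes for all $e$. After clearing denominators, this is a linear relation among sequences $e^a\lambda^e$. Such sequences are linearly independent, so the relation persists, for all real $e$, when the Frobenius eigenvalues are replaced by their absolute values. Letting $e\to0$ shows that the same coefficient of $Z_{\mathrm{top},f}$ vanishes. This proves the second assertion.

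Finally, $Z_{\mathrm{top},P}$ depends only on $\Gamma$ \cite[\S5]{DL92}, so it may be computed with a non-degenerate polynomial over $\QQ$. Let $m$ be the order of a pole $-\alpha$ of $(s+1)Z_{\mathrm{top},P}$. By the above and Theorem \ref{poles}, some pair $(\alpha,m')$ with $m'\ge m$ is effective for $\beta=r=(1,\dots,1)$ and $S=\{1,\dots,n\}$. This condition depends only on $\Gamma$, so Theorem \ref{roots} applies to $P$ itself.
\end{proof}

\begin{example}\label{curves}
A reduced plane curve $f$ has property (M). This is essentially Loeser's theorem, and we only check the form needed here. Smooth points and nodes are immediate, so we exclude them and work on the minimal resolution.

An exceptional curve meeting the other components in at most two points gives no pole. For the other exceptional curves, $-\nu_i/N_i$ is a root of $b_f$; see \cite{Lo88} and \cite[\S5]{De}. A double pole requires two intersecting components with the same ratio. That ratio is then the log canonical threshold \cite{Ve}, which is $<1$, and its negative is a double root \cite{MTV}.

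It remains to treat a simple pole of $\widetilde Z_f$ with real part $-1$. It comes from an exceptional curve with $\nu_i=N_i$ that meets at least three other components. For a branch with characteristic exponents $\beta_i$, semigroup generators $\bar\beta_i\ge\beta_i$ and $e_i=\gcd(\beta_0,\dots,\beta_i)$, such curves have ratios $(\beta_0+\beta_i)/(e_{i-1}\bar\beta_i)<1$. So $f$ has several branches, and $1$ is an eigenvalue of the monodromy on $H^1$. Hence $\widetilde b_f$ has an integral root. All its roots lie in $(-2,0)$, so this root is $-1$.

By Theorem \ref{MT}, the strong monodromy conjecture with multiplicities therefore holds for $P(f_1,\dots,f_n)$ whenever each $f_j$ is a coordinate or a reduced plane curve. It also holds for all further non-degenerate compositions of such functions, in any number of variables.
\end{example}

\begin{remark}
Theorem \ref{MT} does not prove the conjecture for an arbitrary polynomial. It shows that non-degenerate composition cannot create a failure of (M). The hypothesis on multiplicities is used even if one only wants to locate the poles of $g$, since the ideal $(\theta^r)$ in \eqref{effeq} records the orders of the poles attached to the $f_j$. Our argument concerns the $p$-adic and topological zeta functions. We do not know whether it lifts to the Grothendieck rings of \cite{GLM}.
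\end{remark}

\end{document}
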